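\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathcal{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{A Tight Polynomial-Time Approximation for Strip Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{strip packing}, rectangles must be placed without overlap and without rotation in a vertical strip of given width, using as little height as possible.

G\'alvez, Grandoni, Ingala and Khan gave a $(\frac43+\eps)$-approximation that runs in pseudo-polynomial time. Jansen and Rau lowered the factor to $\frac54+\eps$, which is tight in that model. In polynomial time no factor below $\frac32$ is possible unless P=NP, and the best known factor is the $\frac53+\eps$ of Harren, Jansen, Pr\"adel and van Stee.

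We close this gap with a polynomial-time $(\frac32+\eps)$-approximation. We show that height $(\frac32+\eps)OPT$ suffices to group all rectangles above some height threshold into a constant number of blocks and, at the same time, to keep free a thin slot as high as the threshold.

The same factor is achieved when rotations by $90^\circ$ are allowed, and it is tight in that case too.
\end{abstract}

\section{Introduction}

This paper is about \emph{strip packing}, one of the basic two-dimensional packing problems \cite{BCR80,CGJT80,KR00}. An instance consists of a width $W\in\mathbb N$ and a set $\R$ of $n$ rectangles with integer heights and integer widths at most $W$. A \emph{packing} places the rectangles, axis-parallel and unrotated, in $[0,W]\times[0,\infty)$ with pairwise disjoint interiors. Its \emph{height} is the largest $y$-coordinate used, and $OPT$ denotes the minimum height.

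Rectangles of equal height give bin packing, and rectangles of equal width give makespan minimization. If all heights are $1$ and the widths sum to $2W$, then $OPT=2$ exactly when the widths form a yes-instance of \emph{partition}. Hence no polynomial-time algorithm has a factor below $3/2$ unless P=NP.

The first polynomial-time factors were $3$ \cite{BCR80}, $2.7$ \cite{CGJT80} and $2.5$ \cite{Sle80}. Schiermeyer \cite{Sch94} and Steinberg \cite{Ste97} reached $2$, and Harren and van Stee \cite{HvS09} reached $1.9396$. The record of $5/3+\eps$, due to Harren, Jansen, Pr\"adel and van Stee \cite{HJPS14}, has stood since 2011.

The reduction from partition needs large numbers, so it does not restrict pseudo-polynomial-time (PPT) algorithms. In PPT, Jansen and Th\"ole \cite{JT10} obtained $3/2+\eps$, and Nadiradze and Wiese \cite{NW16} obtained $7/5+\eps$. G\'alvez, Grandoni, Ingala and Khan \cite{GGIK16} achieved $4/3+\eps$ with and without rotations (see also \cite{JR17}). Finally, Jansen and Rau \cite{JR19} achieved $5/4+\eps$, matching the lower bound of $5/4$ by Henning, Jansen, Rau and Schmarje \cite{HJRS20}.

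\subsection{Our contribution and techniques}

Up to $\eps$, the PPT factor cannot be improved further. We instead remove the pseudo-polynomial running time, at the smallest possible cost in the factor. For every fixed $\eps>0$ we give a polynomial-time $(3/2+\eps)$-approximation, both without rotations (Theorem~\ref{thm:main}) and with rotations (Theorem~\ref{thm:rot}).

A known scheme for geometric knapsack packs all rectangles, except for a set of arbitrarily small area, into height $(1+\eps)OPT$. The flat leftovers can go on top. The other leftovers have tiny total width but may be as high as $OPT$, and the difficulty is to find room for them. This is also the starting point of \cite{HJPS14}. For the sliced variant of the problem, Eberle, Hommelsheim, Rau and Walzer \cite{EHRW25} show that one can \emph{either} reserve a thin slot of height $OPT$ (an idea from \cite{DJKRT23}) \emph{or} place all rectangles higher than $OPT/2$ side by side.

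We borrow both devices but use them together, with a threshold $\theta\in[1/2,1]$ that depends on the optimal packing. Rectangles higher than $\theta\cdot OPT$ are glued into a few blocks, which the knapsack algorithm can be forced to pack. A slot of height $\theta\cdot OPT$ then holds the leftovers.

To see why the two fit together, let $OPT=1$, and suppose that a rectangle at the left side of the strip has its top at level $1/2+\beta$ with $\beta\in[0,1/4]$. Move everything above level $1/2+\beta$ and everything below level $\beta$ to the top of the packing. This costs height $(1/2-\beta)+\beta=1/2$. In what remains, a rectangle higher than $1-\beta$ has nothing above or below it, so all such rectangles can be collected in one place. The distance from the top of the chosen rectangle to level $3/2$ is also $1-\beta$, so we can take $\theta=1-\beta$.

Our repacking lemma shows that the moved parts can be made slightly narrower than the strip, so that the slot can pass them (Figure~\ref{fig:layout}). When the lemma does not apply, we lift a part of the packing by $1/2$ and slide it sideways over the rest. This opens a slot of height $1$.

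\subsection{Related work}

Kenyon and R\'emila \cite{KR00} gave an asymptotic approximation scheme, and Jansen and Solis-Oba \cite{JS09} reduced its additive term to the largest rectangle height. Asymptotic schemes also exist with rotations \cite{JvS05,JS09}. The $3/2$ hardness persists with rotations (give all rectangles height $W+1$), and we know of no earlier polynomial-time factor below $5/3$ for that variant.

The factor $3/2+\eps$ was known in several restricted or relaxed settings: when every rectangle is small in at least one dimension \cite{GGAJKR23}, for guillotine packings \cite{KLMSW22}, for parallel tasks on non-contiguous machines \cite{Jan12}, and for demand strip packing, where rectangles may be sliced vertically \cite{EHRW25}. The general problem is mentioned as open in \cite{JR19,EHRW25}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes the notation and states the two external results that we use. Section~\ref{sec:repack} proves the repacking lemma, and Section~\ref{sec:struct} proves the structural lemma. The algorithm is given in Section~\ref{sec:algo} and extended to rotations in Section~\ref{sec:rot}. Section~\ref{sec:conc} lists open questions.

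\section{Preliminaries and notations}\label{sec:prelim}

Fix $\eps\le 1/200$ such that $1/\eps$ is a multiple of $4$. It suffices to obtain the factor $3/2+O(\eps)$. By trying the powers of $1+\eps$, we may assume that we know a value $H$ with $OPT\le H\le(1+\eps)OPT$. We divide all widths by $W$ and all heights by $H$. We fix an optimal packing, the \emph{reference packing}, which now lies in $[0,1]^2$. Fractional coordinates are harmless, since in the original units they become integral once the rectangles are pushed left and down.

For a set $F$ of rectangles, $w(F)$ is its total width. We write $F_{>h}$ and $F_{\le h}$ for its members of height more than $h$ and at most $h$. A box of size $w\times h$ has width $w$ and height $h$.

The left, right, bottom and top coordinates of a placed rectangle $R$ are $\ell(R),r(R),b(R),t(R)$. Its \emph{columns} are the points of the open interval $X(R)=(\ell(R),r(R))$, and $X(F)=\bigcup_{R\in F}X(R)$. Sets of columns are always finite unions of intervals, and $|Y|$ is the length of such a set $Y$. We say that $R$ \emph{meets} $Y$ if $X(R)\cap Y\ne\emptyset$, and that $R$ lies \emph{within} $Y$ if $X(R)\subseteq Y$. It \emph{crosses} level $y$ if $b(R)<y<t(R)$.

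Two simple operations preserve feasibility. We can delete columns that no rectangle meets. We can also cut a packing along vertical lines that avoid the interiors of all rectangles, and reorder the pieces.

\subsection{Classification of rectangles}

Let $\sigma_0=\eps$, $\sigma_{i+1}=\sigma_i^{10}$, $L=4/\eps^2$ and $\nu=\sigma_{L/\eps}$. Note that $\nu$ depends only on $\eps$. The rectangles wider than $1/2$ have total height at most $1$. So for some $k\in\{0,\dots,1/\eps-1\}$, the rectangles with width in $(1-\sigma_{kL},\,1-\sigma_{(k+1)L}]$ have total height at most $\eps$. Put $\zeta=\sigma_{(k+1)L}$. A rectangle is
\begin{itemize}
\item \emph{medium} if its width is in that interval;
\item \emph{full} if its width exceeds $1-\zeta$;
\item \emph{border} if it lies within $[0,\zeta]$ or within $[1-\zeta,1]$;
\item \emph{inner} otherwise.
\end{itemize}
Independently of this, a rectangle is \emph{tall} if its height exceeds $1/2$. No two tall rectangles share a column. In particular, the tall border rectangles have total width at most $2\zeta$.

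Let $1-K$ be the total height of the full rectangles. An inner rectangle shares a column with every full rectangle, so their $y$-ranges are disjoint. Deleting the $y$-ranges of the full rectangles therefore gives a packing of the inner rectangles in $[0,1]\times[0,K]$, the \emph{inner packing}. This keeps all $x$-coordinates, and it does not increase the distance of any rectangle from the bottom or from the top. Unless stated otherwise, $y$-coordinates of inner rectangles refer to the inner packing.

The \emph{grid levels} are the multiples of $\eps K$ in $[0,K]$. For grid levels $y\le y'$, let $m(y,y')$ be the total width of the inner rectangles $R$ with $b(R)<y$ and $t(R)>y'$.

\begin{lemma}\label{lem:scale}
There is $\sigma\le\eps$ with $\sigma^{10}\ge\zeta$ such that every inner rectangle has width at most $1-\sigma$, and no value $m(y,y')$ lies in $(\sigma^{10},\sigma]$.
\end{lemma}
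\begin{proof}
There are fewer than $L$ values $m(y,y')$. So one of the $L$ intervals $(\sigma_{i+1},\sigma_i]$ with $kL\le i<(k+1)L$ contains none of them. Take $\sigma=\sigma_i$.
\end{proof}

From now on we use the parameters
\[
\delta=\sigma^3,\qquad \lambda=\sigma^4,\qquad \gamma=\sigma^6,\qquad \mu=\sigma^{10}.
\]
All the inequalities between parameters that we need follow from $\sigma\le\eps\le1/200$ and $\nu\le\zeta\le\mu$. The choices made in this subsection remain valid if the reference packing is reflected horizontally or vertically.

\subsection{Basic packing tools}

The first tool is the guarantee of Next-Fit-Decreasing-Height (NFDH).

\begin{lemma}[Coffman et al.~\cite{CGJT80}]\label{lem:nfdh}
Given rectangles of width at most $1$, height at most $h$ and total area $A$, NFDH packs them into a box of size $1\times(h+2A)$.
\end{lemma}

The second is due to Jansen and Solis-Oba. For boxes of arbitrary shape, with and without rotations, see the Resource Augmentation Packing Lemma of \cite{GGHIKW21} and the remark following it (Lemma~55 in the arXiv version).

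\begin{lemma}[\cite{JS09,GGHIKW21}]\label{lem:knap}
For every constant $\eta>0$ there is a polynomial-time algorithm for the following task. Given rectangles with profits and a box of size $w\times h$, it packs into a box of size $w\times(1+\eta)h$ a subset whose profit is at least $1-\eta$ times the largest profit that fits into the original box. The same holds if rotations by $90^\circ$ are allowed.
\end{lemma}

The third tool is elementary.

\begin{lemma}\label{lem:rows}
The non-tall rectangles that lie within a set $Y$ of columns fit into a box of size $3|Y|\times\frac12$.
\end{lemma}
\begin{proof}
Consider these rectangles in the reference packing and delete the columns outside $Y$. Those below level $1/2$, those above it and those crossing it each fit into a box of size $|Y|\times\frac12$.
\end{proof}

\subsection{Overview of the algorithm}

A \emph{threshold} is a multiple $\theta$ of $\eps$ in $[1/2,1]$. Given $\theta$, let $G$ be the set of rectangles of height more than $\theta$ and width at most $1/2$. The \emph{slot} is an extra rectangle of size $\nu\times\theta$.

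Let $F$ be a set of rectangles with heights in $(\theta,1]$. For each multiple $h$ of $\eps$, we put the members of $F$ with height in $(h,h+\eps]$ side by side, and replace them by one rectangle of the same total width and of height $h+\eps$. The resulting rectangles are the \emph{blocks} of $F$. There are at most $1/(2\eps)$ of them.

The algorithm applies Lemma~\ref{lem:knap} to $\R\setminus G$, the blocks of $G$ and the slot. For rotations we will need some tolerance in the widths of the blocks. A set $G'$ of rectangles with heights in $(\theta,1]$ is a \emph{substitute} for $G$ if
\begin{equation}\label{eq:sub}
w(G'_{>h})\le w(G_{>h})+\nu\, w(G_{\le h})\qquad\text{for every multiple $h\ge\theta$ of $\eps$.}
\end{equation}
Taking $h=\theta$ gives $w(G')\le w(G)$. A reader who is not interested in rotations may assume $G'=G$ throughout.

We call $\theta$ \emph{good} if, for every substitute $G'$, the rectangles of $\R\setminus G$, the blocks of $G'$ and the slot fit together into a box of size $1\times(3/2+24\eps)$. The next two sections show that a good threshold exists.

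\section{A repacking lemma}\label{sec:repack}

We begin with a way of making a packing slightly narrower.

\begin{lemma}\label{lem:narrow}
Let $F$ be a set of inner rectangles packed in a box of size $1\times h_1$ with $h_1\le1$. Let $Y$ be a set of columns with $|Y|\ge\sigma$, and suppose that all members of $F$ that meet $Y$ lie in one horizontal band of height $h_2$. Then, after setting aside rectangles of total height at most $8\eps$, the set $F$ fits into a box of size $(1-\eps\sigma/4)\times(h_1+h_2)$.
\end{lemma}
\begin{proof}
One of the four quarters of $[0,1]$ contains a part of $Y$ of length at least $\sigma/4$. Split this quarter into $1/\eps$ open intervals, each containing a part of $Y$ of length at least $\eps\sigma/4$. By area, the rectangles of width at least $1/4$ have total height at most $4$. So for one of the intervals, say $I$, those with a vertical side in $I$ have total height at most $8\eps$. Set them aside.

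The rectangles that do not meet $Y\cap I$ fit into a box of size $(1-\eps\sigma/4)\times h_1$, since we can delete the columns $Y\cap I$.

The remaining rectangles meet $I$ and lie in the band. Those whose columns do not contain $I$ are narrower than $1/4$, so they all lie within one interval of length $3/4$. Translate them jointly into $[0,3/4]$. A rectangle whose columns contain $I$ has a $y$-range disjoint from those of all other remaining rectangles, so we can push it to the left side on its own. Its width is at most $1-\sigma$. Thus the remaining rectangles fit into a box of size $(1-\sigma)\times h_2$. Stack the two boxes.
\end{proof}

Let $\beta\in[0,1/4]$. If $K>1/2$, the \emph{$\beta$-core} consists of the inner rectangles $R$ with
\[
t(R)>\beta\quad\text{and}\quad b(R)<K-\tfrac12+\beta .
\]
If $K\le1/2$, we define it to be empty. The inner rectangles outside the $\beta$-core lie in at most two bands of total height at most $1/2$. The next lemma narrows these bands, and pays for this with the height that the core does not use.

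\begin{lemma}\label{lem:peel}
For every $\beta\in[0,1/4]$ there are $c\in[0,K]$ and a partition of the inner rectangles into sets $C,D,U$ such that:
\begin{enumerate}
\item $C$ is a subset of the $\beta$-core and lies in a horizontal band of height $c$ of the inner packing;
\item $w(D)\le2\mu$;
\item no member of $U$ is higher than $3/4-\beta$, and after setting aside rectangles of total height at most $16\eps$, the set $U$ fits into a box of size $(1-\eps\sigma/4)\times(K+\frac12-c+6\eps)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $K\le1/2$, take $C=D=\emptyset$ and $c=0$, and apply Lemma~\ref{lem:narrow} with $Y=[0,1]$ and $h_1=h_2=K$.

Let $K>1/2$. Let $y_1$ be the largest grid level that is at most $K-1/2+\beta$, and let $y_0$ be the smallest grid level that is at least $\beta$. Let $U^+$ consist of the inner rectangles with $b(R)\ge y_1$, and let $U^-$ consist of the other inner rectangles with $t(R)\le y_0$. Put $U=U^+\cup U^-$. The two parts lie in bands of height at most $1/2-\beta+\eps$ and $\beta+\eps$. Both numbers are at most $3/4-\beta$.

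Let $u\ge y_1$ be the smallest grid level with $m(y_1,u)\le\mu$, and let $d\le y_0$ be the largest grid level with $m(d,y_0)\le\mu$. They exist because $m(y_1,K)=m(0,y_0)=0$. Let $D$ consist of the inner rectangles outside $U$ with $t(R)>u$ or $b(R)<d$, and let $C$ be the rest. With $c=\max\{0,u-d\}$, the first two claims hold.

We apply Lemma~\ref{lem:narrow} to $U^+$ with $h_2=K-u+\eps$. If $u=y_1$, take $Y=[0,1]$. Otherwise $m(y_1,u-\eps K)>\sigma$, by the choice of $u$ and Lemma~\ref{lem:scale}. The rectangles counted there all cross level $y_1$, so their columns form a set $Y$ with $|Y|>\sigma$. A member of $U^+$ that meets $Y$ lies above one of them, hence above level $u-\eps$, as required.

Symmetrically, Lemma~\ref{lem:narrow} applies to $U^-$ with $h_2=d+\eps$. The two boxes have total height at most $K+1/2-(u-d)+4\eps$. Finally, $u-d\ge y_1-y_0>-2\eps$, so $u-d\ge c-2\eps$.
\end{proof}

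A few blocks may be too high to stand on top of the full rectangles. We will put them beside the narrowest full rectangles, in an L-shaped arrangement of the kind studied in \cite{GGHIKW21}.

\begin{lemma}\label{lem:full}
For $h\in[1/2,1]$, the full rectangles wider than $1-\frac12\big(w(G)+w(G_{>h})\big)$ have total height at most $3/2-h$.
\end{lemma}
\begin{proof}
Let $G^{\ell}$ consist of the members of $G$ with $\ell(R)<1/2$, and let $G^r=G\setminus G^{\ell}$. Every full rectangle has $1/2$ among its columns. So if it shares a column with some member of a set $F\subseteq G^{\ell}$, then it shares one with the rightmost member of $F$. The total height of such full rectangles is at most $1$ minus the height of that member. The same holds for $F\subseteq G^r$ and its leftmost member.

One of the sets $G^{\ell}\cup G^r_{>h}$ and $G^r\cup G^{\ell}_{>h}$ has width at least $\frac12(w(G)+w(G_{>h}))$. Its members have disjoint columns, so every full rectangle in the statement shares a column with one of them. The total height is therefore at most $1/2+(1-h)$.
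\end{proof}

\begin{lemma}[Repacking Lemma]\label{lem:repack}
Let $\beta\in[0,1/4]$, let $\theta\ge3/4-\beta$ be a threshold, let $s\in[\gamma\delta/4,\delta]$, and put $g=K+1/2-\theta+\eps$. Suppose that the rectangles of the $\beta$-core outside $G$ are split into \emph{kept} and \emph{discarded} ones so that the following conditions hold.
\begin{itemize}
\item[(a)] No kept rectangle meets $X(G)$.
\item[(b)] The tall discarded rectangles have total width at most $s/2$. The other discarded rectangles lie within a set of columns of length at most $4\delta$.
\item[(c)] Either $\theta=1/2$, or $K>1/2$ and there is a \emph{notch}. This is a set $N$ of columns such that
\begin{itemize}
\item $|N\setminus X(G)|\ge s$;
\item no boundary point of $N$, except possibly $\sup N$, is a column of a kept rectangle;
\item every kept rectangle that meets $N$ either has its top at level at most $g$, or has height at most $g$ and shares no column with another kept rectangle.
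\end{itemize}
\end{itemize}
Then $\theta$ is good. Moreover, condition (a) always holds if $\theta\ge1-\beta$.
\end{lemma}

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.75,font=\small]
\draw[fill=gray!55] (0,0)--(8,0)--(8,0.5)--(7.85,0.5)--(7.85,0.9)--(7.6,0.9)--(7.6,1.5)--(0,1.5)--cycle;
\node at (3.8,0.75) {full rectangles};
\draw[fill=gray!20] (0,1.5)--(4.8,1.5)--(4.8,4.4)--(0.6,4.4)--(0.6,3.6)--(0,3.6)--cycle;
\node at (2.5,2.8) {kept part of $C$};
\draw[fill=gray!40] (4.8,1.5) rectangle (6.1,4.1);
\draw[fill=gray!40] (6.1,1.5) rectangle (7.5,4.4);
\node at (5.45,2.8) {block}; \node at (6.8,2.8) {block};
\draw[fill=gray!40] (7.5,2.6) rectangle (7.75,7);
\draw[fill=gray!40] (7.75,1.1) rectangle (8,7);
\node[anchor=west] at (8,5.5) {hanging blocks};
\draw[fill=gray!20] (1.4,4.4) rectangle (7.2,7);
\node at (4.3,5.7) {$U$};
\draw (0,3.6) rectangle (0.6,6.9); \node at (0.3,5.3) {$B_1$};
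\draw (0.6,4.4) rectangle (1.2,6.5); \node at (0.9,5.3) {$B_2$};
\draw[thick] (0,0) rectangle (8,7);
\node[anchor=east] at (0,0) {$K-1$};
\node[anchor=east] at (0,1.5) {$0$};
\node[anchor=east] at (0,3.6) {$g$};
\node[anchor=east] at (0,4.4) {$\hat c$};
\node[anchor=east] at (0,7) {$T$};
\end{tikzpicture}
\caption{The packing built in Lemma~\ref{lem:repack} (not to scale). The slot is placed in $B_1$.}
\label{fig:layout}
\end{figure}

\begin{proof}
We prove the last claim first. Let $\theta\ge1-\beta$. In the reference packing, a rectangle outside $G$ that meets $X(G)$ lies below level $\beta$ or above level $1-\beta$. If it is inner, then in the inner packing it lies below level $\beta$ or above level $K-\beta\ge K-1/2+\beta$. So it is not in the $\beta$-core.

Now let $G'$ be a substitute, take $c,C,D,U$ from Lemma~\ref{lem:peel}, and let $\hat c$ be $c$ rounded up to a multiple of $\eps$. We place the floor of the strip at level $K-1$ and put $T=K+1/2+7\eps$. See Figure~\ref{fig:layout}.

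\emph{Full rectangles.} Stack them between levels $K-1$ and $0$, against the left side, with widths non-increasing from the floor upwards.

\emph{Kept rectangles of $C$.} Translate their packing down so that it lies between levels $0$ and $c$. Drop to level $0$ each one that shares no column with another. If $\theta>1/2$, cut at the boundary points of $N$ other than $\sup N$, and reorder the pieces so that the columns of $N$ come first. Then delete the columns that came from $X(G)$, which is allowed by (a). The result lies in $[0,1-w(G)]\times[0,c]$. If $\theta>1/2$, then $s\le1-w(G)$ and no rectangle meeting $(0,s)$ reaches above level $g$.

\emph{Blocks.} Put them side by side in the columns $[1-w(G'),1]$, with heights increasing to the right. They avoid the kept rectangles because $w(G')\le w(G)$. Blocks of height at most $\hat c$ stand on level $0$, and the others hang from level $T$.

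A member of $G$ that is higher than $\hat c$ belongs neither to $C$ nor to $U$. So it is in $D$ or is a border rectangle. By \eqref{eq:sub} with $h=\max\{\hat c,\theta\}$, the hanging blocks have total width at most $2\mu+2\zeta+\nu\le5\mu\le\eps\sigma/8$.

Consider a hanging block of height $h+\eps$. By \eqref{eq:sub} and $\nu\le 1/2$, its left side is at
\[
1-w(G'_{>h})\ \ge\ 1-\tfrac12\big(w(G)+w(G_{>h})\big).
\]
Its bottom is more than $3/2-h$ above the floor. By Lemma~\ref{lem:full}, it avoids the full rectangles.

\emph{The set $U$.} Apart from the rectangles set aside, it fits into $[\eps\sigma/8,\,1-\eps\sigma/8]\times[\hat c,T]$.

\emph{Two thin boxes.} Let
\[
B_1=[0,s]\times[g,g+\theta],\qquad B_2=[s,s+15\delta]\times[\hat c,\hat c+\tfrac12].
\]
Both lie between levels $0$ and $T$. Both lie to the left of $U$, because $16\delta\le\eps\sigma/8$. So $B_2$ is empty. The box $B_1$ is empty as well: for $\theta=1/2$ we have $g\ge\hat c$, and otherwise it stands in the notch.

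Consider the discarded rectangles of $C$, together with the border rectangles and the members of $D$ that are not in $G$. The tall ones among them have total width at most $s/2+4\mu$. Being narrow and outside $G$, they have height at most $\theta$. Since $5\mu\le s/2$, they fit into $B_1$ next to the slot. The non-tall ones lie within a set of columns of length at most $4\delta+4\mu\le5\delta$, so they fit into $B_2$ by Lemma~\ref{lem:rows}.

So far the height is $3/2+7\eps$. Only the medium rectangles and those set aside remain. Stacking them on top adds at most $17\eps$.
\end{proof}

\section{A structural lemma}\label{sec:struct}

This section is devoted to the following statement.

\begin{lemma}[Structural Lemma]\label{lem:struct}
Every reference packing has a good threshold.
\end{lemma}

If $K\le1/2$, every $\beta$-core is empty, and Lemma~\ref{lem:repack} applies with $\beta=1/4$, $\theta=1/2$ and $s=\delta$. From now on we assume $K>1/2$.

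\subsection{Pillars and bars}

By the \emph{core} we mean the $\frac14$-core, that is, the inner rectangles that reach strictly between levels $1/4$ and $K-1/4$. An inner rectangle is \emph{central} if it crosses level $K/2$. Central rectangles belong to the core and have pairwise disjoint columns. Every tall inner rectangle is central.

A \emph{pillar} is an inner rectangle with $b(R)\le1/4$ and $t(R)\ge K-1/4$. It shares no column with any other core rectangle. A \emph{bar} is a core rectangle of width at least $\delta$ that is not a pillar. A bar is \emph{low} if it has a horizontal side at a level in $[K/2,K-1/4)$, and \emph{high} if it has one at a level in $(1/4,K/2]$. Every bar is low or high, and a vertical reflection exchanges the two notions.

The \emph{shadow} $S(Q)$ of a bar $Q$ is the union of $X(Q)$ and the columns of all central rectangles that meet $X(Q)$. It is an open interval of length at least $\delta$, and it has two properties.
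\begin{itemize}
\item[(S1)] A central rectangle that meets $S(Q)$ also meets $X(Q)$, and lies within $S(Q)$. In particular, no pillar meets a shadow.
\item[(S2)] Let $R$ be a central rectangle that meets $S(Q)$. If $Q$ has a horizontal side at a level $y\ge K/2$, then $t(R)\le y$. If $Q$ is high, then $b(R)>1/4$.
\end{itemize}
Property (S1) holds because central rectangles have disjoint columns. Property (S2) holds because a rectangle that meets $X(Q)$ cannot cross the level of a horizontal side of $Q$.

Let $E$ be the set of columns that belong to no shadow and to no pillar. Let $E_0$ be the set of columns of the non-tall pillars.

Suppose that low bars exist. Let $Q$ be one with minimum $\ell(Q)$, let $y\in[K/2,K-1/4)$ be the level of one of its sides, and let $x=\inf S(Q)$. Then
\begin{equation}\label{eq:first}
\text{no shadow of a low bar starts before $x$,}\qquad\text{and}\qquad \ell(Q)<x+\delta.
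\end{equation}
Indeed, a central rectangle that starts before $x$ and meets the columns of a low bar would also meet $X(Q)$. And if $\ell(Q)\ge x+\delta$, then by (S2) the central rectangle starting at $x$ would be a low bar further left than $Q$.

We call the packing \emph{anchored} if, for some such $Q$ and $y$, either $x<\lambda$, or some pillar $P$ has $r(P)\in(x-\lambda,x]$ and $b(P)\le y-1/2$. We call it \emph{loose} if none of its four images under horizontal and vertical reflections, itself included, is anchored. In a loose packing all shadows are contained in $[\lambda,1-\lambda]$.

\subsection{Finding a notch}

\begin{lemma}\label{lem:anchored}
If the packing is not loose, there is a good threshold.
\end{lemma}
\begin{proof}
After reflecting, the packing is anchored, with $Q,y,x$ as above. Let $p=0$ if $x<\lambda$, and $p=r(P)$ otherwise. Put $\beta=y+1/2-K\in[0,1/4)$. The $\beta$-core then consists of the inner rectangles that reach strictly between levels $\beta$ and $y$. Let $\theta$ be $1-\beta$ rounded up to a multiple of $\eps$. In Lemma~\ref{lem:repack}, condition (a) holds and $g\ge y$. Let $N=(p,p+\delta)$ and $s=\delta/2$.

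The point $p$ is not a column of any rectangle of the $\beta$-core. This is clear for $p=0$. Otherwise it follows from $b(P)\le y-1/2\le\beta$ and $t(P)\ge y$.

Let $R$ be a rectangle of the $\beta$-core that meets $N$ and has $t(R)>y$. It crosses level $y$, so it does not meet $X(Q)$. Since $r(Q)\ge p+\delta$, it lies within $[p,\ell(Q)]$, which has length less than $2\delta$ by \eqref{eq:first}. If $R$ is tall, then by (S1) it lies within $[p,x]$, which has length less than $\lambda\le s/2$. Discard all such $R$ outside $G$ and keep the rest. Then (b) holds.

Every inner member of $G$ that meets $N$ is such a tall rectangle $R$, because $\theta\ge3/4>y$. Hence $|N\setminus X(G)|\ge\delta-\lambda-2\zeta\ge s$, and $N$ is a notch.
\end{proof}

\begin{lemma}\label{lem:thin}
If $|E|\ge\gamma$, then $\theta=3/4$ is good.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:repack} with $\beta=1/4$ and $s=\gamma\delta/4$. Condition (a) holds, and $g>K-1/4$.

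The columns outside all shadows form at most $2/\delta$ maximal intervals. One of them, $J$, has $|E\cap J|\ge\gamma\delta/2$. By (S1), a central rectangle that meets $J$ lies within $J$. Every core rectangle that meets $J$ is a pillar or is narrower than $\delta$. So $J$ has an initial interval $I$ with $\gamma\delta/2\le|E\cap I|\le2\delta$ whose endpoints are not columns of central rectangles. Let $N$ be the interior of $E\cap I$.

Discard the non-tall core rectangles that meet $N$. They are narrower than $\delta$ and avoid the columns of pillars. So they lie within the union of $E\cap I$ and two intervals of length $\delta$, and (b) holds.

Every other core rectangle that meets $N$ is tall, hence central, and is not a pillar. So it lies within $N$, has height less than $K-1/4\le3/4$, and shares no column with another kept rectangle. In particular, only border members of $G$ can meet $N$. Thus $|N\setminus X(G)|\ge\gamma\delta/2-2\zeta\ge s$, and $N$ is a notch.
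\end{proof}

\begin{lemma}\label{lem:short}
If the packing is loose, $|E|<\gamma$ and $|E_0|\ge4\gamma$, then there is a good threshold.
\end{lemma}
\begin{proof}
Let $h_0$ be minimal such that the pillars of height at most $h_0$ have total width at least $4\gamma$, and let $N$ be the set of their columns. Then $K-1/2\le h_0\le1/2$. We use Lemma~\ref{lem:repack} with $\beta=1/4$, with $s=2\gamma$, and with $\theta$ equal to $K+1/2-h_0$ rounded up to a multiple of $\eps$. Then $g\ge h_0$. Also $K\le\theta\le1$, so $G$ contains only border rectangles.

Discard the pillars of height less than $h_0$ and the core rectangles that lie within $E$. These pillars are not tall and have total width less than $4\gamma$, so (b) holds. The set $N$ is a notch, since $|N\setminus X(G)|\ge4\gamma-2\zeta\ge s$.

For (a), suppose that a kept rectangle $R$ meets $X(G)$, say in $[0,\zeta]$. If $R$ is not a pillar, then $X(R)\cap[0,\lambda]\subseteq E$, because the packing is loose. Since $|E|<\lambda-\zeta$, the rectangle $R$ ends before $\lambda$. So it lies within $E$ and was discarded. If $R$ is a pillar, its height is at least $h_0$. Since $h_0+\theta>1$, it cannot share a column with a member of $G$. Both cases are contradictory.
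\end{proof}

\subsection{A slot of full height}

The next lemma does not use the repacking lemma. Lifting the upper half of a packing by $OPT/2$ is a device that goes back at least to \cite{JT10}. Here we combine it with a horizontal move.

\begin{lemma}\label{lem:lift}
If the packing is loose, $|E\cup E_0|<5\gamma$ and there is a bar, then $\theta=1$ is good.
\end{lemma}
\begin{proof}
For $\theta=1$ there are no blocks, and we only need room for the slot. Put $E^*=E\cup E_0$, and remove from the inner packing all rectangles that lie within $E^*$. Every remaining central rectangle is a tall pillar or lies within a shadow. Call a remaining rectangle \emph{upper} if $b(R)\ge K/2$, and \emph{lower} if $t(R)\le K/2$.

\emph{Two steps in the central row.} After reflecting, there is a low bar. Let $x_1$ and $x_2$ be the infimum and the supremum of the union of the shadows of the low bars. Then $\lambda\le x_1\le x_2-\delta$ and $x_2\le1-\lambda$. By (S1), neither point is a column of a central rectangle. We claim that for remaining central rectangles $R$ and $R'$,
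\begin{equation}\label{eq:step}
r(R)\in(x_1-\lambda,x_1]\ \text{ and }\ \ell(R')\in[x_1,x_1+\lambda)\quad\Longrightarrow\quad t(R')\le b(R)+\tfrac12 .
\end{equation}
Take $Q$ and $y$ as in \eqref{eq:first}, so that $x_1=\inf S(Q)$. Then $t(R')\le y$ by (S2). If $R$ is a pillar, then $b(R)>y-1/2$, because the packing is not anchored. Otherwise $R$ lies within the shadow of a bar that is not low, and $b(R)>1/4>y-1/2$ by (S2). This proves \eqref{eq:step}. Its mirror image holds at $x_2$ for the same reason.

\emph{Ceilings.} Let $\rho=\eps\lambda/2$, and note that $\rho/2\ge50\gamma$. The upper rectangles whose columns contain $[\lambda/2,x_2-\lambda]$ have total height at most $1$. So do those whose columns contain $[x_1+\lambda,1-\lambda/2]$. Hence there is $\tau\in\{\rho,2\rho,\dots,\lambda/2\}$ such that those of the first kind with $\ell(R)\in(\tau-\rho,\tau)$ and those of the second kind with $1-r(R)\in(\tau-\rho,\tau)$ have total height at most $2\eps$. Set them aside.

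A remaining upper rectangle is a \emph{left ceiling} if $\ell(R)<\tau$ and $r(R)>x_2-\lambda$. It is a \emph{right ceiling} if $r(R)>1-\tau$ and $\ell(R)<x_1+\lambda$. Let $z$ be the lowest bottom level of a ceiling, with $z=K$ if there is none.

Everything so far is symmetric under horizontal reflection. So if ceilings exist, we may assume that $z$ is attained by a left ceiling. By the choice of $\tau$ and $\delta\ge2\lambda$, its columns contain $(\tau-\rho,x_1+\lambda)$. Whether or not ceilings exist, we conclude that
\begin{equation}\label{eq:ceil}
\text{a rectangle $R$ with $b(R)<z$ that meets $(\tau-\rho,x_1+\lambda)$ has $t(R)\le z$.}
\end{equation}

\emph{The move.} Lift by $1/2$ all central rectangles with $r(R)\le x_1$ and all upper rectangles with $\ell(R)<x_1+\lambda$. Among these, shift to the right by $\tau$ those with $r(R)>\tau-\rho$ and $b(R)<z$. Coordinates always refer to the positions before the move. We check that the result is a packing in $[0,1]\times[0,K+1/2]$.
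\begin{itemize}
\item Shifted rectangles stay in the strip. A central one now ends before $x_1+\lambda$. An upper one has $b(R)<z$, so it is not a right ceiling, and $r(R)\le1-\tau$.
\item A rectangle that is lifted but not shifted has $r(R)\le\tau-\rho$ or $b(R)\ge z$. In the first case it lies to the left of all shifted rectangles. In the second case it lies above them, by \eqref{eq:ceil}.
\item A lifted upper rectangle now lies above level $K/2+1/2\ge K$, so it avoids all unlifted rectangles.
\item A lifted central rectangle $R$ now lies above level $1/2\ge K/2$ and ends before $x_1+\lambda$. So it avoids the lower rectangles and the unlifted upper ones. If it now shares a column with an unlifted central rectangle $R'$, then \eqref{eq:step} applies, and $R$ lies above $R'$.
\end{itemize}

\emph{The slot.} We claim that the box
\[
B=[\tau-\rho/2,\ \tau]\times[z-\tfrac12,\ z+\tfrac12]
\]
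is now empty. Every column in $(\tau-\rho,\lambda)\setminus E^*$ belongs to a tall pillar. By \eqref{eq:ceil}, such a pillar has its bottom below level $z-1/2$. Such columns exist, so $z>1/2$ and $B\subseteq[0,1]\times[0,K+1/2]$.

Shifted rectangles lie to the right of $B$, and so do the unlifted central and upper ones. The other lifted rectangles lie to the left of $B$ or above it. Finally, let $R$ be a lower rectangle that meets $(\tau-\rho/2,\tau)$. Either $R$ lies within $(\tau-\rho,\lambda)$, or it covers a part of this interval of length at least $\rho/2>|E^*|$. Since $R$ does not lie within $E^*$, in both cases it meets $(\tau-\rho,\lambda)\setminus E^*$. So it lies under one of the pillars just described, and $t(R)<z-1/2$. This proves the claim.

The box $B$ has height $1$ and width at least $50\gamma$. In the reference packing, the border rectangles and the rectangles within $E^*$ use columns of total length at most $2\zeta+5\gamma$. So they fit into $B$ next to the slot. We stack the full rectangles, the medium rectangles and those set aside on top. The height is at most $(K+1/2)+(1-K)+3\eps=3/2+3\eps$.
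\end{proof}

\subsection{Concluding the proof}

By Lemmas~\ref{lem:anchored}, \ref{lem:thin} and~\ref{lem:short}, we may assume that the packing is loose, that $|E|<\gamma$, and that $|E_0|<4\gamma$. If there is a bar, Lemma~\ref{lem:lift} applies.

If there is no bar, every non-tall core rectangle lies within $E\cup E_0$. Discard all of these, and use Lemma~\ref{lem:repack} with $\beta=1/4$, $\theta=1/2$ and $s=\delta$. A kept rectangle is tall, so (a) holds. Conditions (b) and (c) are immediate. This proves Lemma~\ref{lem:struct}.\qed

\section{The final algorithm}\label{sec:algo}

The algorithm tries every candidate $H$ and every threshold $\theta$, and returns the lowest complete packing that it finds. Apart from the constant $\nu$, it needs none of the other parameters. Consider the correct $H$ and a good threshold $\theta$.

Form a knapsack instance from $\R\setminus G$, the blocks of $G$ and the slot. Each block and the slot have profit $1$, and each other rectangle has profit equal to its area. The total profit is at most $2+1/(2\eps)\le1/\eps$. Since $G$ is a substitute for itself, the whole instance fits into a box of size $1\times(3/2+24\eps)$.

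Run the algorithm of Lemma~\ref{lem:knap} on this box with $\eta=\eps^2\nu$. It loses profit at most $\eps\nu<1$. So it packs the slot and all blocks, and the leftover rectangles have total area at most $\eps\nu$. We complete the packing in three steps.
\begin{enumerate}
\item Replace each block by its members.
\item Put the leftovers of height more than $\eps$ side by side in the slot. Their total width is at most $\nu$. Their height is at most $\theta$, because a higher rectangle outside $G$ has area more than $1/4$.
\item Pack the other leftovers on top with NFDH. By Lemma~\ref{lem:nfdh}, this adds height at most $3\eps$.
\end{enumerate}
The final height is at most $(1+\eta)(3/2+24\eps)+3\eps\le3/2+28\eps$. In the original units this is at most $(3/2+28\eps)(1+\eps)OPT$. Since $\eta$ depends only on $\eps$, the running time is polynomial in the length of the binary input. Rescaling $\eps$ gives the main result.

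\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, strip packing admits a polynomial-time $(\frac32+\eps)$-approximation algorithm.
\end{theorem}

\section{Extension to the case with rotations}\label{sec:rot}

Now let the reference packing be an optimal packing with rotations. Lemma~\ref{lem:struct} gives a good threshold $\theta$ for the rectangles as they are oriented there. The algorithm can guess $H$ and $\theta$, but it no longer knows $G$.

An orientation of a rectangle is \emph{feasible} if its scaled width and height are at most $1$. A rectangle is \emph{forced} if its scaled area is at most $1/4$ and all its feasible orientations have height more than $\theta$. The set $F$ of forced rectangles can be computed, and $F\subseteq G$. We will glue only these rectangles into blocks, so we have to choose their orientations.

\begin{lemma}\label{lem:orient}
One can compute in polynomial time a list of orientations of $F$ such that one of them, together with $G\setminus F$ in its reference orientation, is a substitute for $G$.
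\end{lemma}
\begin{proof}
Only members of $F$ with two feasible orientations need a decision. The original side lengths $a\le a'$ of such a rectangle lie in $(H/2,H]$. Its scaled width is $a/W$ when it stands \emph{upright}, and $a'/W$ when it lies \emph{flat}. Both widths are in $(\kappa/2,\kappa]$, where $\kappa=H/W$. Its \emph{type} is the pair of its two scaled heights, rounded up to multiples of $\eps$. There are at most $1/\eps^2$ types.

Let $q=2/(\eps^2\nu)$. For each type we consider two families of choices:
\begin{itemize}
\item[(i)] at most $q$ rectangles lie flat, and the others stand upright;
\item[(ii)] in order of non-increasing $a'/a$, a prefix stands upright, and the others lie flat.
\end{itemize}
The list consists of all combinations over the types. It has polynomial size.

If the reference packing has at most $q$ flat rectangles of a type, we copy its choice using (i). Otherwise we use (ii), with the shortest prefix for which the total width of the type is at most its value in the reference packing.

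In the second case, the total width of the upright rectangles exceeds its reference value by at most $\kappa$. This is clear if the prefix is empty. Otherwise, note that turning a rectangle upright saves total width $(a'-a)/W$ and uses upright width $a/W$. By the greedy rule for fractional knapsack, any prefix saves at least as much as every set of no larger upright width. Our prefix without its last element saves less than the reference choice, so its upright width is smaller. The last element adds at most $\kappa$.

Let $G'$ be the resulting version of $G$, and fix a multiple $h\ge\theta$ of $\eps$. A type contributes to $w(G'_{>h})$ its total width, its upright width, or nothing, according to whether both, one or none of its heights exceed $h$. The same is true for $w(G_{>h})$. So its contribution can grow only if exactly one height exceeds $h$ and we used (ii), and then it grows by at most $\kappa$. If this happens for some type, then $G_{\le h}$ contains more than $q$ flat rectangles of that type, so $w(G_{\le h})>q\kappa/2$. The total growth is then at most $\kappa/\eps^2=\nu q\kappa/2<\nu\,w(G_{\le h})$. This proves \eqref{eq:sub}.
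\end{proof}

Take the orientation given by Lemma~\ref{lem:orient}. Each block of the substitute splits into a block of $F$ and individual members of $G\setminus F$. Since $\theta$ is good, the blocks of $F$, the slot and the suitably rotated rectangles of $\R\setminus F$ fit into height $3/2+24\eps$.

We assign profits as in Section~\ref{sec:algo} and run the version of Lemma~\ref{lem:knap} with rotations, in the original units. Again the slot and all blocks are packed. If one of them is rotated, we rotate its contents with it. Each leftover has area at most $\eps\nu$ and is not forced, so it has a feasible orientation of height at most $\theta$. We give it that orientation and finish as before.

\begin{theorem}\label{thm:rot}
For every fixed $\eps>0$, strip packing with rotations admits a polynomial-time $(\frac32+\eps)$-approximation algorithm.
\end{theorem}

\section{Conclusions}\label{sec:conc}

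Assuming P$\ne$NP, the infimum of the polynomial-time approximation factors for strip packing is exactly $3/2$, with or without rotations. By \cite{JR19,HJRS20}, the corresponding value in pseudo-polynomial time is $5/4$. We do not know whether either value can be attained without the additive $\eps$. Our running time also depends very badly on $\eps$, because the slot is extremely thin. It is natural to ask for a running time of the form $f(\eps)\cdot n^{O(1)}$.

\end{document}
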